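\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\bE{{\mathbb E}}
\def\cV{{\mathcal V}}
\def\cO{{\mathcal O}}
\def\X{{\mathbf X}}
\def\Y{{\mathbf Y}}
\def\G{{\mathbf G}}
\def\y{{\mathbf y}}
\def\s{{\mathbf s}}
\def\tr{\operatorname{tr}}
\def\Tr{\operatorname{Tr}}
\def\Re{\operatorname{Re}}
\def\eps{\varepsilon}

\begin{document}

\title[Quenched large deviations for a random projection]
{Quenched large deviations for a random projection matrix
and several Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We fix a typical sample of $d$ independent GUE matrices and study large
deviations of their joint distribution with a random projection of half rank.
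On a natural analytic family of tracial states $\tau_\lambda$,
$\lambda\in(-1,1)^d$, the rate is determined completely. It equals
$-\frac14\sum_i\log(1-\lambda_i^2)$ on the closed Euclidean unit ball, and
outside the ball no projection with such a joint distribution exists. The same
theorem holds for a Haar unitary. It evaluates the spherical integral of $d$
pairs of GUE matrices up to a phase transition, which is located exactly.
\end{abstract}

\maketitle

\section*{Introduction}

Ben Arous and Guionnet \cite{BG} proved the large deviation principle for the
eigenvalues of one Gaussian matrix. Hiai and Petz \cite{HP} proved it for the
whole joint distribution of two independent random projections, using the
fact that two projections generate an algebra of type I. For general tuples
one has the upper bound of Biane, Capitaine and Guionnet \c{}\cite{BCG}. This
bound is now known not to be sharp even when the rate is finite \cite{OA,Je},
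and the existence of a limiting rate is open (see \cite{GHR}). Spherical
integrals show the same division. The limit of
\[
\frac1{N^2}\log\int_{U(N)}
\exp\Big(N\sum_{i=1}^d\theta_i\Tr(A_iV^*B_iV)\Big)\,dV
\]
was found by Guionnet and Zeitouni \cite{GZ} for $d=1$ and every coupling.
For $d\ge2$ its existence was proved by Collins, Guionnet and Maurel-Segala
\cite{CGM} for small couplings.

This paper does not settle the existence problem for three or more
projections. It treats the quenched form of the problem, in which all matrices
but one are frozen at a typical value, and gives a sharp answer beyond the
range of small couplings. Let $G_1,\dots,G_d$ be frozen GUE matrices, let $P$
be a random projection of rank $N/2$, and put $V=2P-1$. The most economical
way to obtain $\tr(G_iVG_iV)\approx\lambda_i$, when the $G_i$ may also
deviate, leads to a tracial state $\tau_\lambda$. Its rate is
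\[
-\frac14\sum_{i=1}^d\log(1-\lambda_i^2),\qquad\lambda\in(-1,1)^d .
\]
We prove that this is also the quenched rate if $\sum_i\lambda_i^2\le1$, and
that the quenched rate is $+\infty$ if $\sum_i\lambda_i^2>1$. The analogous
statement for a Haar unitary gives a closed formula for the spherical integral
above with independent GUE arguments, together with the exact set of couplings
where the formula is valid. For equal couplings this set is
$|\theta|\le\sqrt d/(d-1)$. The formula is analytic on the whole real line, so
the transition cannot be seen in the perturbation series. Beyond the
transition we prove a strict inequality, but we do not show that the integral
has a limit there. Projections of other ranks are not treated.

The threshold is a matrix counterpart of the Kesten--Stigum threshold
\cite{KS}, and the plan of the proof comes from the stochastic block model.
The second moment method below the threshold follows Mossel, Neeman and Sly
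\cite{MNS}. Here the second moment is an integral over two random projections,
which is where \cite{HP} enters. In the unitary case it is the integral known
from the Hagedorn transition \cite{Su,AM}. Above the threshold we add a little
side information, a device used for instance in \cite{DAM}, and compare
classical with free Fisher information as in \cite{BCG,JP}. In the unitary
case the almost sure nonexistence could also be deduced from the strong
convergence theorem of \cite{BC}. The entropy argument given here covers both
cases and yields an explicit cost in the scale $N^2$.

Section 1 introduces the correlated Gaussian ensemble and its limit
$\tau_\lambda$. Section 2 bounds the second moment of its density. The entropy
estimate and the main theorem are in Section 3. Section 4 applies the theorem
to spherical integrals, to Voiculescu's modified free entropy, and to a
two-block version of a question of Jekel.

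\section{Joint distribution of the correlated ensemble}

Write $\tr$ for the normalized trace of $M_N(\bC)$, and give the selfadjoint
matrices the inner product $N\Tr(AB)$. A GUE matrix is then a standard
Gaussian vector. We treat two cases together, labelled by $\beta$.

\begin{itemize}
\item[$\beta=1$.] Here $N$ is even and
$\cV_N=\{2P-1:P\text{ a projection of rank }N/2\}$. The $i$th component of a
tuple $\X$ is one selfadjoint matrix $\X_i=X_i$. We put $X_i':=X_i$ and
$J_V\X_i:=VX_iV$.
\item[$\beta=2$.] Here $\cV_N=U(N)$. The $i$th component is a pair
$\X_i=(X_i,X_i')$, and $J_V\X_i:=(V^*X_i'V,\,VX_iV^*)$.
\end{itemize}
In both cases $1\le i\le d$, and $J_V$ is an orthogonal involution of trace
zero on a real space of dimension $\beta N^2$. Let $\nu_N$ be the invariant
probability measure on $\cV_N$. Let $\gamma_N$ be the law of a tuple
$\G=\G(N)$ of $\beta d$ independent GUE matrices. Set
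\[
q_i(\X,V):=\tr(X_iV^*X_i'V),\qquad
m_i(\X):=\tfrac12\tr(X_i^2+X_i'^{\,2}).
\]

The joint $*$-distribution of $(\X,V)$ is denoted by $\tau_{\X,V}$.
Distributions carry the topology of convergence of moments, and neighborhoods
are open. We write $\|\X\|$ for the largest operator norm in the tuple, and
$\|\X\|_2^2$ for the sum of the $\tr X^2$ over its $\beta d$ matrices.

Two standard facts will be used repeatedly. First, every neighborhood $\cO$ of
a given distribution contains a smaller one $\cO'$ such that, for some
$\delta>0$ and all $N$ and $V\in\cV_N$,
\begin{equation}\label{stab}
\|\X\|,\|\X^0\|\le3,\quad\|\X-\X^0\|_2<\delta,\quad\tau_{\X^0,V}\in\cO'
\quad\Longrightarrow\quad\tau_{\X,V}\in\cO .
\end{equation}
Second, a centered Gaussian measure $\mu$ with covariance at most $2$ satisfies
\begin{equation}\label{conc}
\mu(A)\,\mu\Big\{\X:\inf_{\X^0\in A}\|\X-\X^0\|_2\ge\delta\Big\}
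\le e^{-\delta^2N^2/8}
\end{equation}
for every Borel set $A$ (see \cite{Le}).

Fix $\lambda\in(-1,1)^d$ and put $|\lambda|:=(\sum_i\lambda_i^2)^{1/2}$. Choose
real $a_i,b_i$ with $a_i^2+b_i^2=1$ and $2a_ib_i=\lambda_i$. For $V\in\cV_N$ let
$\pi_V$ be the law of the tuple
\[
\Y_i:=(a_i+b_iJ_V)\G_i,\qquad1\le i\le d .
\]
Its $i$th component has covariance $1+\lambda_iJ_V$, whose inverse is
$(1-\lambda_iJ_V)/(1-\lambda_i^2)$. Hence the density $L_V:=d\pi_V/d\gamma_N$ is
given by
\begin{equation}\label{dens}
\frac1{N^2}\log L_V(\X)=I(\lambda)+\beta\sum_{i=1}^d
\frac{\lambda_iq_i(\X,V)-\lambda_i^2m_i(\X)}{2(1-\lambda_i^2)},
\end{equation}
where
\[
I(\lambda):=-\frac\beta4\sum_{i=1}^d\log(1-\lambda_i^2).
\]
Let $\Pi_N$ be the law of $(\Y,V)$ when $V$ has law $\nu_N$. The density of $\Y$
under $\Pi_N$ is $L_N:=\int L_V\,d\nu_N(V)$.

In a tracial $W^*$-probability space take a standard semicircular family $\s$
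of $\beta d$ elements and a unitary $v$ free from it. For $\beta=1$ let $v$ be a
symmetry of trace zero, and for $\beta=2$ a Haar unitary. Define
$\y_i:=(a_i+b_iJ_v)\s_i$, and let $\tau_\lambda$ be the distribution of $(\y,v)$.
It depends continuously on $\lambda$. Put
\[
\tilde y_i:=v^*y_i'v,\qquad
r_i:=\frac{\lambda_i\tilde y_i-\lambda_i^2y_i}{1-\lambda_i^2}.
\]

We use asymptotic freeness in the following form \cite[\S5.4]{AGZ}. Independent
GUE matrices are asymptotically free, in probability, from any bounded sequence
of deterministic tuples that converges in distribution. Since the norms of GUE
matrices have bounded moments, expectations of products of traces converge as
well. In particular, $\tau_{\Y,V}\to\tau_\lambda$ in probability under $\Pi_N$.

\begin{lemma}\label{L-1.1}
\begin{itemize}
\item[(i)] The family $\y$ is standard semicircular. The elements
$y_i,\tilde y_i$ form a semicircular family with
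$\tau(y_iy_j)=\tau(\tilde y_i\tilde y_j)=\delta_{ij}$ and
$\tau(y_i\tilde y_j)=\lambda_i\delta_{ij}$.
\item[(ii)] If $\s^0$ is standard semicircular and free from $(\y,v)$, then
$(e^{-t/2}\y+\sqrt{1-e^{-t}}\,\s^0,\,v)$ has distribution
$\tau_{e^{-t}\lambda}$.
\item[(iii)] Let $z$ be circular and free from $(\y,v)$. Let $\zeta$ be a
$*$-polynomial in $\y,v,z$, and let $\partial_i$ be the free difference quotient
with respect to $y_i$. Then
\[
\tau(y_i\zeta)-(\tau\otimes\tau)(\partial_i\zeta)=\tau(r_i\zeta).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The conjugates of $\s$ by distinct powers of $v$ are free. With
$\tilde s_i=v^*s_i'v$ we have $y_i=a_is_i+b_i\tilde s_i$ and
$\tilde y_i=b_is_i+a_i\tilde s_i$. For $\beta=2$ we also have
$y_i'=a_is_i'+b_ivs_iv^*$. This gives (i).

For matrices, the operation in (ii) changes the covariance $1+\lambda_iJ_V$ into
$1+e^{-t}\lambda_iJ_V$. Letting $N\to\infty$ gives (ii).

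Let $f$ be the density of a Gaussian measure, or of a mixture of translates of
one by bounded vectors. Integration by parts in the variable $X_i$ gives
\begin{equation}\label{ibp}
\int\big\{\tr(X_i\zeta)-(\tr\otimes\tr)(\partial_i\zeta)\big\}f\,d\gamma_N
=\int\tr\big((\nabla_i\log f)\,\zeta\big)f\,d\gamma_N
\end{equation}
for every polynomial $\zeta$ in $\X$ and constant matrices. By \eqref{dens},
\[
\nabla_i\log L_V=\frac{\lambda_iV^*X_i'V-\lambda_i^2X_i}{1-\lambda_i^2}
\]
in both cases. Take $f=L_V$, substitute an independent Ginibre matrix for $z$,
average, and let $N\to\infty$. This proves (iii).
\end{proof}

\begin{lemma}\label{L-1.2}
We have $\Pi_N(\|\Y\|\le3)\to1$. For every neighborhood $\cO$ of $\tau_\lambda$
there is $c>0$ such that, for large $N$,
\[
\Pi_N\big(\|\Y\|\le3,\ \tau_{\Y,V}\notin\cO\big)\le e^{-cN^2}.
\]
\end{lemma}

\begin{proof}
The first claim follows from $\|\Y\|\le\sqrt2\,\|\G\|$ and $\|\G\|\to2$.

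Choose $\cO'$ and $\delta$ as in \eqref{stab}, and put
$A_V:=\{\X:\|\X\|\le3,\ \tau_{\X,V}\in\cO'\}$. There is a neighborhood
$\mathcal U$ of the distribution of $v$ such that $\pi_V(A_V)\ge1/2$ whenever $N$
is large and the distribution of $V$ lies in $\mathcal U$. Otherwise some
sequence of deterministic $V$ would contradict asymptotic freeness. For these
$V$, \eqref{stab} and \eqref{conc} bound the conditional probability in question
by $2e^{-\delta^2N^2/8}$.

If $\beta=1$, every $V$ has the distribution of $v$. If $\beta=2$, the remaining
$V$ have measure at most $e^{-c'N^2}$, by the large deviation theorem for Haar
unitaries \cite[\S5.4]{HPb}.
\end{proof}

At $\tau_\lambda$ one has $q_i=\lambda_i$ and $m_i=1$, so the right-hand side of
\eqref{dens} equals $I(\lambda)$ there. It follows that $I(\lambda)$ is the rate
of $\tau_\lambda$ under $\gamma_N\otimes\nu_N$, for every $\lambda$. We shall
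determine when it is still the rate after $\G$ is frozen.

\section{Second moment and the product of two reflections}

Let $V_1,V_2$ be independent with law $\nu_N$, and put $u:=V_1^*V_2$. For
$\beta=2$ this is a Haar unitary. For $\beta=1$ and $n=N/2$, the eigenvalues of
$u$ are $e^{\pm i\theta_1},\dots,e^{\pm i\theta_n}$, where the numbers
$c_j=\cos\theta_j$ have joint density proportional to
\[
\Delta(c)^2=\prod_{j<k}(c_j-c_k)^2\qquad\text{on }[-1,1]^n .
\]
This is the Jacobi ensemble of Collins \cite{Co}; see \cite[Lemma 1.1 and
Example 4.5]{HP}. The rate function of \cite{HP} in this case can be written as
$\frac12\sum_k(\tr u^k)^2/k$. We need a version of this for finite $N$.

\begin{lemma}\label{L-2.1}
Let $\alpha_1,\dots,\alpha_p$ be real if $\beta=1$ and complex if $\beta=2$. Then
\[
\bE\exp\Big(\beta\Re\sum_k\alpha_k\Tr u^k\Big)
\le C_N\exp\Big(\frac\beta2\sum_kk|\alpha_k|^2\Big),
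\]
where $C_N=2\sqrt N$ for $\beta=1$ and $C_N=1$ for $\beta=2$.
\end{lemma}

\begin{proof}
Put $w(\theta):=\exp(2\Re\sum_k\alpha_ke^{ik\theta})$, and let $D_N(w)$ be its
$N\times N$ Toeplitz determinant. Since $\log w$ has mean zero, $D_N(w)$
increases with $N$. By the strong Szeg\H o theorem its limit is
$\exp(\sum_kk|\alpha_k|^2)$ (see \cite[Chapters 2 and 6]{Si}). For $\beta=2$ the
expectation equals $D_N(w)$, and we are done.

Let $\beta=1$. Then $w$ is even, so we may regard it as a function of
$c=\cos\theta$. Set
\[
M_{a,b}(w):=\int_{[-1,1]^n}\Delta(c)^2\prod_{j=1}^n
w(c_j)(1-c_j)^a(1+c_j)^b\,dc_j,\qquad M_\pm:=M_{\pm1/2,\,\mp1/2}.
\]
The expectation equals $M_{0,0}(w)/M_{0,0}(1)$. The Schwarz inequality gives
$M_{0,0}(w)^2\le M_+(w)M_-(w)$.

Now $D_N(w)$ is the Gram determinant in $L^2((-\pi,\pi),w\,d\theta/2\pi)$ of the
functions $\sqrt2\cos(j+\frac12)\theta$ and $\sqrt2\sin(j+\frac12)\theta$,
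$0\le j<n$. The cosines are orthogonal to the sines. After division by
$\cos(\theta/2)$ and $\sin(\theta/2)$ respectively, they become polynomials of
degree $j$ in $c$. Heine's formula for the two Gram determinants therefore gives
\[
D_N(w)=\frac{M_+(w)M_-(w)}{M_+(1)M_-(1)} .
\]
Since $M_+(1)=M_-(1)$, it remains to show that $M_+(1)/M_{0,0}(1)\le2\sqrt N$.

We have $M_{a,b}(1)=n!\prod_{j<n}h_j$, where $h_j$ is the squared norm of the
$j$th monic Jacobi polynomial. For $M_+$ it is $\pi4^{-j}$, and for $M_{0,0}$ it
is $\frac2{2j+1}4^j\binom{2j}j^{-2}$. The quotient is $\pi/2$ for $j=0$. For
$j\ge1$ the bound $\binom{2j}j\le4^j/\sqrt{\pi j}$ shows that the quotient is at
most
\[
1+\frac1{2j}\le\Big(\frac{2j+1}{2j-1}\Big)^{1/2}.
\]
Thus the product of the quotients is at most $\frac\pi2\sqrt{2n-1}\le2\sqrt N$.
\end{proof}

\begin{prop}\label{P-2.2}
If $|\lambda|<1$ and $p_k:=\sum_i\lambda_i^{2k}$, then
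\[
\int L_N^2\,d\gamma_N\le C_N\prod_{k=1}^\infty(1-p_k)^{-\beta/2}<\infty .
\]
\end{prop}

\begin{proof}
Let $A,B$ be symmetric operators of norm less than $1$ on a Euclidean space.
Consider the densities of the centered Gaussian measures with covariances $1+A$
and $1+B$ with respect to the standard one. The integral of their product is
$\det(1-AB)^{-1/2}$. Indeed, $(1+A)^{-1}+(1+B)^{-1}-1$ is positive definite, and
\[
(1+A)\big[(1+A)^{-1}+(1+B)^{-1}-1\big](1+B)=1-AB .
\]
The trace of $(J_{V_1}J_{V_2})^k$ is $\beta|\Tr u^k|^2$. Consequently
\[
\int L_N^2\,d\gamma_N
=\bE\prod_{i=1}^d\det(1-\lambda_i^2J_{V_1}J_{V_2})^{-1/2}
=\bE\exp\Big(\frac\beta2\sum_{k\ge1}\frac{p_k}k|\Tr u^k|^2\Big).
\]

Take independent real ($\beta=1$) or complex ($\beta=2$) variables $g_k$ with
density proportional to $e^{-\beta|g|^2/2}$. Note that $\Tr u^k$ is real when
$\beta=1$. By Lemma \ref{L-2.1}, the last expectation with the sum truncated at
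$k\le p$ is
\[
\bE\exp\Big(\beta\Re\sum_{k\le p}\sqrt{p_k/k}\,g_k\Tr u^k\Big)
\le C_N\,\bE\exp\Big(\frac\beta2\sum_{k\le p}p_k|g_k|^2\Big)
=C_N\prod_{k\le p}(1-p_k)^{-\beta/2}.
\]
Let $p\to\infty$. The product converges because $p_k\le|\lambda|^{2k}$.
\end{proof}

\section{Quenched large deviation theorem}

We first show that, when $|\lambda|>1$, an arbitrarily noisy observation of $v$
already reveals a fixed amount of it.

\begin{lemma}\label{L-3.1}
Assume $|\lambda|>1$ and put $\kappa:=\sum_{j\ge0}(2j+1)|\lambda|^{-j}$. Let $z$ be
a standard circular element free from $(\y,v)$. For every $\eps>0$ and every $i$,
the algebra $W^*(\y,\sqrt\eps\,v+z)$ contains a selfadjoint $\zeta$ with
\[
\|\zeta\|_2\le\kappa^2,\qquad\tau(r_i\zeta)=\lambda_i .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{L-1.1}(i), we can realize $y_i$ and $\tilde y_i$ on a full Fock
space as the semicircular operators of vectors $e_i$ and $\tilde e_i$. Each of
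the two systems is orthonormal, and
$\langle e_i,\tilde e_j\rangle=\lambda_i\delta_{ij}$. Let $W(\xi)$ be the Wick
operator of a tensor $\xi$. We use two facts \cite{Bo,BS}. If $\xi$ has degree
$n$, then $\|W(\xi)\|\le(n+1)\|\xi\|$. For real vectors $f_k,g_k$,
\begin{multline}\label{wick}
W(f_1\otimes\dots\otimes f_n)\,W(g_n\otimes\dots\otimes g_1)\\
=\sum_{j=0}^n\Big(\prod_{k>j}\langle f_k,g_k\rangle\Big)
W(f_1\otimes\dots\otimes f_j\otimes g_j\otimes\dots\otimes g_1).
\end{multline}

For a word $w=(w_1,\dots,w_n)$ in $\{1,\dots,d\}$ let $\bar w$ be its reverse. Put
$\lambda_w:=\prod_k\lambda_{w_k}$ and $e_w:=e_{w_1}\otimes\dots\otimes e_{w_n}$,
and define $\tilde e_w$ likewise. There is a polynomial $U_w$, a product of
Chebyshev polynomials, such that $U_w(y)=W(e_w)$ and
$U_w(\tilde y)=W(\tilde e_w)$. Define
\[
k_j:=\sum_{|w|=j}\lambda_wW(\tilde e_w\otimes e_{\bar w}),\qquad
K:=\sum_{j\ge0}|\lambda|^{-2j}k_j ,
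\]
with $k_0=1$. Since $\|k_j\|_2=|\lambda|^j$, the series converges in norm and
$\|K\|\le\kappa$.

Put $h:=\sqrt\eps\,v+z$ and
\[
T_n:=\sum_{|w|=n}\lambda_wU_w(y')\,h\,U_w(y)^*\in W^*(\y,h).
\]
We have $U_w(y')v=vU_w(\tilde y)$. So \eqref{wick} gives
\[
T_n=\sqrt\eps\,v\sum_{j=0}^n|\lambda|^{2(n-j)}k_j
+\sum_{|w|=n}\lambda_wU_w(y')\,z\,U_w(y)^* .
\]
By the freeness of $z$, the elements $U_w(y')zU_w(y)^*$ are orthonormal. Hence
the last sum has $2$-norm $|\lambda|^n$. As $|\lambda|>1$, it follows that
$\eps^{-1/2}|\lambda|^{-2n}T_n\to vK$ in $2$-norm. Thus $vK\in W^*(\y,h)$, and we
may take
\[
\zeta:=(vK)^*y_i'(vK)=K^*\tilde y_iK .
\]
Clearly $\|\zeta\|_2\le\kappa^2$.

It remains to compute $\tau(r_i\zeta)=\langle\tilde y_iKr_i,K\rangle$. The element
$r_i$ is the semicircular operator of
$\rho:=(\lambda_i\tilde e_i-\lambda_i^2e_i)/(1-\lambda_i^2)$. This vector is
orthogonal to every $e_j$, and $\langle\rho,\tilde e_i\rangle=\lambda_i$. View $K$
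as a vector of the Fock space. All its components of positive degree have their
last tensor factor in the span of the $e_j$. Therefore $Kr_i=K\otimes\rho$.

After left multiplication by $\tilde y_i$, every term still ends in $\rho$, and so
is orthogonal to $K$, with one exception. The exception is the annihilation part
applied to $k_0\otimes\rho=\rho$, which is $\lambda_i$ times the vacuum. Hence
$\tau(r_i\zeta)=\lambda_i$.
\end{proof}

For a neighborhood $\cO$ of $\tau_\lambda$ and $R>0$, let $E_{N,R}(\cO)$ be the set
of all $\X$ with $\|\X\|\le R$ for which some $V\in M_N(\bC)$ satisfies
$\|V\|\le R$ and $\tau_{\X,V}\in\cO$. Here $V$ need not be unitary and $N$ need not
be even.

\begin{prop}\label{P-3.2}
Assume $|\lambda|>1$, and put
\[
c(\lambda):=\frac{|\lambda|^{1/2}-1}{2d}
\Big(\sum_{j\ge0}(2j+1)|\lambda|^{-j/2}\Big)^{-4}>0 .
\]
Then for every $R$,
\[
\inf_\cO\ \limsup_{N\to\infty}\frac1{N^2}\log\gamma_N\big(E_{N,R}(\cO)\big)
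\le-c(\lambda).
\]
\end{prop}

\begin{proof}
Denote the left-hand side by $-c$; we may assume that $c<\infty$. Along a
subsequence of $N$ we can choose neighborhoods $\cO_N$ shrinking to
$\tau_\lambda$ with $\gamma_N(E_{N,R}(\cO_N))\ge e^{-(c+o(1))N^2}$. Let $\Y$ have the
law $\gamma_N$ conditioned on this set. Let $V=V(\Y)$ be the first matrix with
$\tau_{\Y,V}\in\cO_N$ in a fixed dense sequence of the ball $\|V\|\le R$. Writing $D$
for relative entropy, we have $D(\Y\,|\,\gamma_N)\le(c+o(1))N^2$.

Fix $\eps>0$ and put $H:=\sqrt\eps\,V+Z$. Here $Z$ is an independent Ginibre matrix
with entries of variance $1/N$, and we call its law $\gamma_N^0$. Given $\Y$, the
matrix $H$ is a translate of $Z$. Hence
\[
D\big((\Y,H)\,|\,\gamma_N\otimes\gamma_N^0\big)
=D(\Y\,|\,\gamma_N)+\eps N^2\,\bE\tr V^*V\le(c+\eps+o(1))N^2 .
\]
Let $\mu^H$ be the conditional law of $\Y$ given $H$. The chain rule, applied in
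the other order, yields
\begin{equation}\label{chain}
\bE\,D(\mu^H\,|\,\gamma_N)\le(c+\eps+o(1))N^2 .
\end{equation}

Define $t>0$ by $e^t=|\lambda|^{1/2}$, and put
$\Y(t):=e^{-t/2}\Y+\sqrt{1-e^{-t}}\,\G$ with $\G$ independent of $(\Y,Z)$. Let $f^H$
be the density, with respect to $\gamma_N$, of the conditional law of $\Y(t)$ given
$H$. Along the Ornstein--Uhlenbeck flow the relative entropy has derivative
$-\frac12\mathcal J_s$, where $\mathcal J_s$ is the relative Fisher information at
time $s$. Moreover $\mathcal J_t\le e^{-(t-s)}\mathcal J_s$ for $s\le t$ (see
\cite[Chapter 5]{BGL}). Integrating over $0<s<t$, we get for each $i$
\begin{equation}\label{rlsi}
N^2\int\tr\big((\nabla_i\log f^H)^2\big)f^H\,d\gamma_N
\le\frac2{e^t-1}\,D(\mu^H\,|\,\gamma_N).
\end{equation}

Put $\lambda^0:=e^{-t}\lambda$, so that $|\lambda^0|=|\lambda|^{1/2}>1$. By asymptotic
freeness and Lemma \ref{L-1.1}(ii), $(\Y(t),V,Z)$ converges in distribution to
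$(\y,v,z)$. Here $(\y,v)$ has distribution $\tau_{\lambda^0}$, and $z$ is circular
and free from it.

Let $\zeta$ be a selfadjoint polynomial in $\y$, $h=\sqrt\eps\,v+z$ and $h^*$. Apply
\eqref{ibp} to $f^H$, with $H$ as a constant matrix, and average over $H$. By the
Schwarz inequality, \eqref{chain} and \eqref{rlsi}, we obtain in the limit
\[
\big|\tau(y_i\zeta)-(\tau\otimes\tau)(\partial_i\zeta)\big|^2
\le\frac{2(c+\eps)}{e^t-1}\,\|\zeta\|_2^2 .
\]
By Lemma \ref{L-1.1}(iii) the left-hand side is $|\tau(r_i\zeta)|^2$, with $r_i$
formed from $\lambda^0$. In this form the inequality extends by continuity to all
selfadjoint $\zeta\in W^*(\y,h)$.

Choose $i$ with $(\lambda_i^0)^2\ge1/d$, and take $\zeta$ from Lemma \ref{L-3.1} for
the parameter $\lambda^0$. We find $c+\eps\ge c(\lambda)$. Since $\eps$ is arbitrary,
the proof is complete.
\end{proof}

We can now state the main result. The tuples $\G(N)$ are defined on one
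probability space, with any dependence between different $N$. Put
\[
\Gamma_N(\X,\cO):=\{V\in\cV_N:\tau_{\X,V}\in\cO\}.
\]

\begin{thm}\label{T-3.3}
Let $d\ge1$, $\beta\in\{1,2\}$ and $\lambda\in(-1,1)^d$. The following hold almost
surely, with $\cO$ running over the neighborhoods of $\tau_\lambda$.
\begin{itemize}
\item[(a)] If $|\lambda|\le1$, then
\[
\inf_\cO\liminf_{N\to\infty}\frac1{N^2}\log\nu_N\big(\Gamma_N(\G,\cO)\big)
=\inf_\cO\limsup_{N\to\infty}\frac1{N^2}\log\nu_N\big(\Gamma_N(\G,\cO)\big)
=-I(\lambda).
\]
\item[(b)] If $|\lambda|>1$, there is a nonrandom $\cO$ such that
$\Gamma_N(\G,\cO)$ is empty for all large $N$.
\end{itemize}
\end{thm}

\begin{proof}
Almost surely $\|\G\|\le3$ for all large $N$. So (b) follows from Proposition
\ref{P-3.2} with $R=3$ and the Borel--Cantelli lemma.

For (a), fix $\eps>0$. By \eqref{dens}, for all sufficiently small $\cO$,
\begin{equation}\label{near}
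e^{N^2(I(\lambda)-\eps)}\le L_V(\X)\le e^{N^2(I(\lambda)+\eps)}
\qquad\text{whenever }\tau_{\X,V}\in\cO .
\end{equation}
Thus $\nu_N(\Gamma_N(\G,\cO))\le e^{-N^2(I(\lambda)-\eps)}L_N(\G)$. Since
$\bE L_N(\G)=1$, Markov's inequality and the Borel--Cantelli lemma give
\begin{equation}\label{upper}
\limsup_{N\to\infty}\frac1{N^2}\log L_N(\G)\le0\qquad\text{almost surely.}
\end{equation}
This proves the upper bound.

For the lower bound assume first that $|\lambda|<1$. Given $\cO$, choose $\cO'$ and
$\delta$ as in \eqref{stab}, with $\cO'$ so small that \eqref{near} holds on it. Set
\[
F(\X):=\mathbf 1_{\{\|\X\|\le3\}}\int_{\Gamma_N(\X,\cO')}L_V(\X)\,d\nu_N(V),
\qquad A_N:=\{F\ge1/2\}.
\]
Then $F\le L_N$, and $\int F\,d\gamma_N\to1$ by Lemma \ref{L-1.2}. On the other hand,
\[
\int F\,d\gamma_N\le\frac12+\Big(\gamma_N(A_N)\int L_N^2\,d\gamma_N\Big)^{1/2}.
\]
Proposition \ref{P-2.2} therefore gives $\gamma_N(A_N)\ge c'/\sqrt N$ for some $c'>0$
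and all large $N$.

By \eqref{conc} and the Borel--Cantelli lemma, almost surely for all large $N$ there
is $\X^0\in A_N$ with $\|\G-\X^0\|_2<\delta$. Now \eqref{stab} and \eqref{near} imply
\[
\nu_N\big(\Gamma_N(\G,\cO)\big)\ge\nu_N\big(\Gamma_N(\X^0,\cO')\big)
\ge\tfrac12e^{-N^2(I(\lambda)+\eps)} .
\]
The lower bound follows on letting $\eps$ and $\cO$ run through countable families.

Finally let $|\lambda|=1$. Any neighborhood of $\tau_\lambda$ is a neighborhood of
$\tau_{(1-1/k)\lambda}$ for large $k$. Since $I$ is continuous, the lower bound
follows from the case already treated.
\end{proof}

\section{Applications to spherical integrals and free entropy}

For $\theta\in\bR^d$ consider the random spherical integral
\[
F_N(\theta):=\frac1{N^2}\log\int_{\cV_N}
\exp\Big(\frac{\beta N}2\sum_{i=1}^d\theta_i\Tr(G_iV^*G_i'V)\Big)\,d\nu_N(V).
\]
We parameterize $\theta$ by $\lambda\in(-1,1)^d$ through
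\[
\theta_i=\frac{\lambda_i}{1-\lambda_i^2},\qquad\text{that is,}\qquad
\lambda_i=\frac{2\theta_i}{1+\sqrt{1+4\theta_i^2}},
\]
and put
\[
F(\theta):=\beta\sum_{i=1}^d
\Big(\frac{\theta_i\lambda_i}2+\frac14\log(1-\lambda_i^2)\Big).
\]

\begin{thm}\label{T-4.1}
The following hold almost surely.
\begin{itemize}
\item[(a)] If $|\lambda|\le1$, then $F_N(\theta)\to F(\theta)$ and
\[
\lim_{\delta\searrow0}\limsup_{N\to\infty}\frac1{N^2}
\log\nu_N\{V:|q(\G,V)-\lambda|<\delta\}=-I(\lambda).
\]
The same is true with $\liminf$ in place of $\limsup$.
\item[(b)] If $|\lambda|>1$, then $\limsup_NF_N(\theta)<F(\theta)$, and the limit
displayed in {\rm(a)} is strictly smaller than $-I(\lambda)$.
\end{itemize}
\end{thm}

\begin{proof}
Since $m_i(\G)\to1$ almost surely, \eqref{dens} gives
\[
F_N(\theta)=F(\theta)+\frac1{N^2}\log L_N(\G)+o(1).
\]
It also gives, for some constant $C$ and all large $N$,
\[
\nu_N\{V:|q(\G,V)-\lambda|<\delta\}\le e^{-N^2(I(\lambda)-C\delta)}L_N(\G).
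\]

Let $|\lambda|\le1$. By \eqref{near} and Theorem \ref{T-3.3}(a),
$\liminf_NN^{-2}\log L_N(\G)\ge0$. Together with \eqref{upper}, this proves the
convergence of $F_N(\theta)$ and the upper bound for $q$. The lower bound for $q$ is
contained in Theorem \ref{T-3.3}(a).

Let $|\lambda|>1$, and take $\cO$ from Theorem \ref{T-3.3}(b). Almost surely, for all
large $N$,
\[
L_N(\G)=\mathbf 1_{\{\|\G\|\le3\}}
\int_{\cV_N\setminus\Gamma_N(\G,\cO)}L_V(\G)\,d\nu_N(V).
\]
By Lemma \ref{L-1.2} the right-hand side has expectation at most $e^{-cN^2}$. Hence
$\limsup_NN^{-2}\log L_N(\G)\le-c$ almost surely, and both assertions of (b) follow.
\end{proof}

\begin{example}
Take $\beta=2$ and equal couplings $\theta$, and write
$\ell=2\theta/(1+\sqrt{1+4\theta^2})$. For $d\ge2$ we have
\[
\frac1{N^2}\log\int_{U(N)}
\exp\Big(N\theta\sum_{i=1}^d\Tr(G_iV^*G_i'V)\Big)\,dV
\longrightarrow d\Big(\theta\ell+\frac12\log(1-\ell^2)\Big)
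\]
almost surely if and only if $|\theta|\le\sqrt d/(d-1)$. For $d=1$ the formula holds
for every $\theta$. The right-hand side is real analytic on $\bR$. Hence for $d\ge2$
no limit point of the left-hand side, as a function of $\theta$, is analytic on
$\bR$.
\end{example}

\begin{example}
Let $\chi(\y:v)$ be Voiculescu's free entropy of $\y$ in the presence of the real and
imaginary parts of $v$ \cite{Vo}. The family $\y$ is standard semicircular, so the
Gaussian density is constant on its microstates up to a factor negligible in the
scale $N^2$. Therefore
\[
\chi(\y:v)-\chi(\y)=\sup_R\inf_\cO\limsup_{N\to\infty}
\frac1{N^2}\log\gamma_N\big(E_{N,R}(\cO)\big).
\]
Theorem \ref{T-3.3}(a) and Proposition \ref{P-3.2} now give
\[
\chi(\y:v)=\chi(\y)\quad\text{if }|\lambda|\le1,\qquad
\chi(\y:v)\le\chi(\y)-c(\lambda)\quad\text{if }|\lambda|>1 .
\]
For $\beta=1$ and $d=2$, this is a sharp transition for the entropy of two free
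semicircular elements in the presence of a single projection.
\end{example}

\begin{example}
The counterexamples to $\chi=\chi^*$ in \cite{OA,Je} rest on a hidden block structure
that persists under the Ornstein--Uhlenbeck flow. Jekel \cite[\S1.3]{Je} asks whether
the Wasserstein distance of his matrix models from the GUE has a phase transition at
large times. We answer the corresponding question for two hidden blocks.

Let $\beta=1$ and $d\ge2$. Put $X_i:=(G_i+VG_iV)/\sqrt2$, where $V$ has law $\nu_N$.
Let $\X(t):=e^{-t/2}\X+\sqrt{1-e^{-t}}\,\G^0$ for $t>0$, with $\G^0$ an independent
GUE tuple. Then $(\X(t),V)$ has law $\Pi_N$ with $\lambda_i=e^{-t}$. In particular,
$\X(t)$ is asymptotically standard semicircular for every $t$. Let $w_N(t)$ be the
$L^2$-Wasserstein distance between its law and $\gamma_N$, for the norm
$\|\cdot\|_2$. We claim that
\[
\liminf_{N\to\infty}w_N(t)>0\quad\text{if }t<\tfrac12\log d,\qquad
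w_N(t)=O\Big(\frac{\sqrt{\log N}}N\Big)\quad\text{if }t>\tfrac12\log d .
\]

In the second case Jensen's inequality and Proposition \ref{P-2.2} give
\[
D(\X(t)\,|\,\gamma_N)\le\log\int L_N^2\,d\gamma_N=O(\log N).
\]
Talagrand's inequality \cite{Ta} reads $N^2w_N(t)^2\le2D(\X(t)\,|\,\gamma_N)$, and the
bound follows.

In the first case suppose that $w_N(t)\to0$ along a subsequence. Then Lemma
\ref{L-1.2} and \eqref{stab} give $\gamma_N(E_{N,3}(\cO))\to1$ along it, for every
$\cO$. This contradicts Proposition \ref{P-3.2}.
\end{example}

\end{document}
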